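\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\R}{\mathbb{R}}
\newcommand{\E}{\mathbb{E}}
\newcommand{\I}{\mathcal{I}}
\newcommand{\eps}{\varepsilon}

\begin{document}

\title{A ratio ergodic theorem for actions of solvable groups}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
Hochman showed that in the group $\bigoplus_{n=1}^\infty\Z$ no sequence of finite sets satisfies Hopf's ratio ergodic theorem for all actions at once. We prove that this is only a failure of uniformity. Every non-singular action of a countable virtually solvable group, or of a countable amenable linear group, has an increasing F\o lner sequence along which the ratio ergodic theorem holds almost everywhere, for all $L^1$ functions. In groups of polynomial growth the sequence can be made of balls.

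The main ingredient is a dichotomy for $\Z^d$: over an ergodic non-singular action, the skew product by almost every homomorphism $\Z^d\to\R^j$ is either ergodic or dissipative. It yields a maximal inequality whose constant does not depend on $d$.
\end{abstract}

\section{Introduction}

Fix a countable group $G$ and a left action $x\mapsto T^gx$ on a standard $\sigma$-finite measure space $(X,m)$. Suppose that the action is ergodic and preserves $m$. When $m$ is infinite one normalizes an ergodic sum by a second ergodic sum, and so for finite $F\subseteq G$ we put
\[
R_F(\varphi,\psi)=\frac{\sum_{g\in F}\varphi\circ T^g}{\sum_{g\in F}\psi\circ T^g}.
\]
The action \emph{satisfies the ratio ergodic theorem along} $\{F_n\}$ if
\[
R_{F_n}(\varphi,\psi)\to\frac{\int\varphi\,dm}{\int\psi\,dm}\qquad m\text{-a.e.}
\]
for all $\varphi,\psi\in L^1(m)$ with $\int\psi\,dm\neq0$. We call $\{F_n\}$ \emph{universal} if this is so for every such action on a non-atomic space.

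For finite $m$, Lindenstrauss \cite{Lin} provided good sequences in every amenable group. For infinite $m$ the list is much shorter. Hopf \cite{Hopf} treated $\Z$. Feldman \cite{Fel}, under a recurrence assumption, and Hochman \cite{Ho1} treated $\Z^d$ (see also \cite{DJ}), and Jarrett \cite{Jar} treated the Heisenberg groups. These sequences are universal, and in the multiparameter cases the proofs rest on the Besicovitch covering property. In \cite{Ho2} Hochman showed that, under a technical assumption, such a property is forced on any universal sequence. He deduced that $\Z^\infty=\bigoplus_{n=1}^\infty\Z$ has no universal sequence, and that in the Heisenberg group no sequence of standard word balls is universal.

The known substitutes each give up part of the conclusion. For groups of polynomial growth one can ask for convergence only along a set of indices of density one \cite{Ho2}. One can let the averaging sets vary with the point $x$, or with an auxiliary random parameter \cite{BN,Dan,AP}. Closest to the present work, Danilenko \cite{Dan} showed that for an action of an amenable group there is a F\o lner sequence that works for a countable family of functions specified in advance.

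In the counterexamples of \cite{Ho2} the sequence is given first and the action is built to defeat it. They leave open whether a \emph{given} action has a sequence along which Hopf's theorem holds in its original form, with fixed finite sets, pointwise convergence and arbitrary integrable functions. This question is raised, along with its universal version, in the introduction of \cite{Jar}. We answer it for all solvable groups.

\begin{thm}\label{thm:main}
Every ergodic measure-preserving action of a countable virtually solvable group $G$ satisfies the ratio ergodic theorem along some F\o lner sequence $F_1\subseteq F_2\subseteq\cdots$ with $\bigcup F_n=G$.
\end{thm}

This applies to $\Z^\infty$, where by \cite{Ho2} the dependence on the action cannot be removed. It also applies to polycyclic groups, lamplighter groups, the solvable Baumslag--Solitar groups and free solvable groups. As far as we know, the statement was not known for any group of exponential growth. It cannot be obtained from a countable dense family of functions by passing to a subsequence. In Section \ref{sub:example} the ratios converge on a dense subspace of $L^1$, and yet tend to infinity for one integrable function.

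We work in the non-singular setting of Hurewicz \cite{Hur}, without assuming ergodicity or freeness. Let $G$ act non-singularly on a standard probability space $(X,\mu)$, with Radon--Nikodym derivatives $\omega_g=d(\mu\circ T^g)/d\mu$ and invariant $\sigma$-algebra $\I$. Write
\[
S_Ff=\sum_{g\in F}\omega_g\cdot f\circ T^g,\qquad A_Ff=\frac{S_Ff}{S_F1}.
\]
Say that $G$ has \emph{abelian length at most $s$} if every finitely generated subgroup has a finite subnormal series in which at most $s$ factors are abelian and all the others are locally finite.

\begin{thm}\label{thm:nonsingular}
Let $G$ have abelian length at most $s<\infty$ and act non-singularly on $(X,\mu)$. There is an increasing F\o lner sequence $\{F_n\}$ with union $G$ such that
\begin{equation}\label{eq:limit}
A_{F_n}f\to\E(f|\I)\quad\text{a.e.}\qquad\text{for every }f\in L^1(\mu).
\end{equation}
Moreover there are sets $E_n$ with $\sum_n\mu(X\setminus E_n)<\infty$ such that, for all $f\in L^1(\mu)$ and $t>0$,
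\[
\mu\Big(\sup_n1_{E_n}A_{F_n}|f|>t\Big)\le3(2^s+2)\frac{\|f\|_1}{t}.
\]
\end{thm}

Every countable amenable subgroup of $GL_k(\mathbb K)$, over any field, has finite abelian length. Indeed its finitely generated subgroups are virtually solvable by the Tits alternative, and by Zassenhaus' theorem solvable subgroups of $GL_k(\mathbb K)$ have derived length bounded in terms of $k$ (see \cite{Weh} for both). By taking a disjoint union, one sequence can be made to serve any countable collection of actions.

For abelian groups the constant in the maximal inequality is $12$, whatever the rank. This is the essential point, because $\Z^\infty$ is a union of copies of $\Z^d$ whose Besicovitch constants tend to infinity. We obtain it from the following result. Given a non-singular action of $\Z^d$ and a real $j\times d$ matrix $\xi$, define an action on $X\times\R^j$ by
\[
T_\xi^n(x,u)=(T^nx,u+\xi n).
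\]

\begin{thm}\label{thm:dichotomy}
For Lebesgue-a.e.\ $\xi$, every $T_\xi$-invariant function is independent of $u$ on the conservative part of $T_\xi$. In particular, if $T$ is ergodic then for a.e.\ $\xi$ the action $T_\xi$ is either ergodic or totally dissipative.
\end{thm}

This is a non-singular counterpart of the theorem of Pugh and Shub \cite{PS} on ergodic elements of probability-preserving $\R^d$-actions, and it is close in spirit to Marstrand's projection theorem \cite{Mar}. Conservativity of $T_\xi$ is a form of the directional recurrence studied in \cite{JS}.

Our method also gives a companion to the two results of \cite{Ho2} on balls. Once the action is fixed, convergence in density can be replaced by ordinary convergence.

\begin{thm}\label{thm:balls}
Let $G$ have polynomial growth and let $B_n$ be the balls for a finite symmetric generating set. For every non-singular action of $G$, \eqref{eq:limit} holds along some subsequence of $\{B_n\}$.
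\end{thm}

We do not know whether Theorem \ref{thm:main} holds for all amenable groups. Our proof loses a factor of two for each abelian layer, and it does not reach, for instance, Grigorchuk's group. Nor do we know of an action of a countable group that has no good sequence.

Section \ref{sec:one-scale} reduces the ergodic theorem to a property of a single averaging set and shows that this property passes to group extensions. It proves Theorems \ref{thm:main}, \ref{thm:nonsingular} and \ref{thm:balls}, assuming one statement about $\Z^d$. That statement and Theorem \ref{thm:dichotomy} are proved in Section \ref{sec:Zd}.

\section{One scale is sufficient}\label{sec:one-scale}

\subsection{Preliminaries}

From now on actions are non-singular, on standard probability spaces which may have atoms, unless stated otherwise. The operators $U_gf=\omega_g\cdot f\circ T^g$ preserve positivity and the integral, and $U_hU_g=U_{gh}$. Hence
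\begin{equation}\label{eq:translate}
S_{gF}f=S_F(U_gf),\qquad S_{Fg}f=\omega_g\cdot(S_Ff)\circ T^g,
\end{equation}
and for $v,f\ge0$,
\begin{equation}\label{eq:adjoint}
\int v\cdot S_Ff\,d\mu=\int f\cdot\sum_{g\in F}v\circ T^{g^{-1}}\,d\mu .
\end{equation}
Multiplication by an invariant function commutes with $S_F$. We allow $F$ to be infinite, provided that $S_F1<\infty$ a.e.

The first lemma is the usual covering estimate at a single scale.

\begin{lem}\label{lem:small-diameter}
If $VV^{-1}\subseteq F$ then $\int S_{V^{-1}}f/S_F1\,d\mu\le\int f\,d\mu$ for $f\ge0$.
\end{lem}

\begin{proof}
By \eqref{eq:adjoint} and \eqref{eq:translate}, the left side is $\int f\sum_{g\in V}\omega_g/S_{Fg}1\,d\mu$. For $g\in V$ we have $V\subseteq Fg$, so the sum is at most $1$.
\end{proof}

By a \emph{coboundary} we mean a function $w-U_gw$ with both $w$ and $U_gw$ bounded.

\begin{lem}\label{lem:coboundaries}
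The span of the coboundaries is dense in $\{f\in L^1:\E(f|\I)=0\}$. Furthermore,
\begin{equation}\label{eq:coboundary}
|S_F(w-U_gw)|\le\|w\|_\infty S_{gF\setminus F}1+\|U_gw\|_\infty S_{g^{-1}F\setminus F}1 .
\end{equation}
\end{lem}

\begin{proof}
Coboundaries have conditional expectation zero by \eqref{eq:adjoint}. For each $g$, the $w$ with $w$ and $U_gw$ bounded are dense in $L^1$. So a function in $L^\infty$ that annihilates all coboundaries is invariant, and then it annihilates every $f$ with $\E(f|\I)=0$. The Hahn--Banach theorem gives the first claim.

For the second, $S_F(w-U_gw)=S_{F\setminus gF}w-S_{gF\setminus F}w$, and $S_{F\setminus gF}w=S_{g^{-1}F\setminus F}(U_gw)$ by \eqref{eq:translate}.
\end{proof}

Thus the space $\mathcal D$ spanned by the coboundaries and the bounded invariant functions is dense in $L^1$.

\begin{lem}\label{lem:in-measure}
Let $F_i\subseteq G$ and $E_i\subseteq X$, with $\mu(E_i)\to1$. Suppose that $\int_{E_i}A_{F_i}f\,d\mu\le C\int f\,d\mu$ for all $i$ and $f\ge0$, and that $S_{gF_i\setminus F_i}1/S_{F_i}1\to0$ in measure for every $g\in G$. Then for all $f\in L^1$ and $g\in G$,
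\[
A_{F_i}f\to\E(f|\I)\qquad\text{and}\qquad\frac{S_{gF_i\setminus F_i}f}{S_{F_i}1}\to0\qquad\text{in measure.}
\]
\end{lem}

\begin{proof}
The first limit holds on $\mathcal D$ by \eqref{eq:coboundary}, and the second holds for bounded $f$. The second expression is dominated by $A_{F_i}(U_g|f|)$. So after multiplication by $1_{E_i}$ both operators have norm at most $C$ on $L^1$, and both limits extend to all of $L^1$.
\end{proof}

\subsection{The maximal inequality}

\begin{defn}\label{def:good}
Let $K\subseteq G$ be finite, with $1_G\in K$. A finite set $F\supseteq K$ is \emph{$(K,\eps,C)$-good} for a given action if there is a set $E$ with $\mu(E)>1-\eps$ such that
\begin{enumerate}
\item[(a)] $\int_EA_Ff\,d\mu\le C\int f\,d\mu$ for every $f\ge0$;
\item[(b)] $S_{KF\setminus F}1\le\eps\,S_F1$ on $E$.
\end{enumerate}
The group $G$ is \emph{$C$-controlled} if every action of $G$ has a $(K,\eps,C+\eps)$-good set for every $K$ and every $\eps>0$.
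\end{defn}

Condition (b) is a F\o lner condition weighted by the action. It will play the role of temperedness in Lindenstrauss' covering argument \cite{Lin}, which we adapt with a fractional cover in place of a random one. Condition (a) bounds the overlaps within one scale. When $\mu$ is invariant it holds automatically with $C=1$.

\begin{thm}\label{thm:criterion}
Let $K_n\ni1_G$ be finite symmetric sets increasing to $G$. Suppose that $F_n$ is $(K_n,2^{-n},C)$-good, with associated set $E_n$, and that $F_n\subseteq K_{n+1}$. Then
\[
\mu\Big(\sup_n1_{E_n}A_{F_n}|f|>t\Big)\le3(C+1)\frac{\|f\|_1}{t}
\]
for all $f\in L^1$ and $t>0$, and \eqref{eq:limit} holds.
\end{thm}

\begin{proof}
Assume $f\ge0$ and fix $N$. Put $Z_n=S_{F_n}1$ and $D_n=E_n\cap\{A_{F_n}f>t\}$. We select subsets $D_n'\subseteq D_n$ for $n=N,N-1,\dots,1$, in this order. Once $D_n'$ has been selected, let
\[
b_n=\sum_{g\in F_n}\frac{1_{D_n'}}{Z_n}\circ T^{g^{-1}},\qquad b_n^+=\sum_{g\in K_nF_n}\frac{1_{D_n'}}{Z_n}\circ T^{g^{-1}}.
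\]
The rule of selection is
\[
D_n'=\Big\{x\in D_n:\ \sum_{n<k\le N}b_k(T^gx)<1\text{ for every }g\in F_n\Big\}.
\]
By \eqref{eq:adjoint}, condition (a) gives $b_n\le C$ a.e., and condition (b) gives $\int b_n^+\,d\mu\le2\mu(D_n')$.

If $b_n(y)>0$ then $y=T^gx$ with $x\in D_n'$ and $g\in F_n$, so $\sum_{k>n}b_k(y)<1$. Taking the least such $n$, we find that $\sum_nb_n\le C+1$. Therefore
\[
t\sum_n\mu(D_n')\le\sum_n\int_{D_n'}A_{F_n}f\,d\mu=\int f\sum_nb_n\,d\mu\le(C+1)\|f\|_1 .
\]

It remains to count the rejected points. If $k>n$ and $g\in F_n$, then $g^{-1}F_k\subseteq K_kF_k$, and hence $b_k\circ T^g\le b_k^+$. Consequently $\sum_kb_k^+\ge1$ on $\bigcup_n(D_n\setminus D_n')$. This set thus has measure at most $2\sum_k\mu(D_k')$, and
\[
\mu\Big(\bigcup_{n\le N}D_n\Big)\le3\sum_n\mu(D_n')\le3(C+1)\frac{\|f\|_1}{t}.
\]
Letting $N\to\infty$ proves the maximal inequality.

By the Borel--Cantelli lemma, a.e.\ $x$ lies in all but finitely many $E_n$. So (b) and \eqref{eq:coboundary} give \eqref{eq:limit} for every $f'\in\mathcal D$. For $f\in L^1$ and $f'\in\mathcal D$ we then have, a.e.,
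\[
\limsup_n|A_{F_n}f-\E(f|\I)|\le\sup_n1_{E_n}A_{F_n}|f-f'|+\E(|f-f'|\,|\,\I).
\]
The right side tends to $0$ in measure as $f'\to f$ in $L^1$.
\end{proof}

\subsection{Balls in groups of polynomial growth}

\begin{proof}[Proof of Theorem \ref{thm:balls}]
By Theorem \ref{thm:criterion} it is enough to find a constant $C$ such that, for all $K$ and $\eps$, arbitrarily large balls are $(K,\eps,C)$-good.

By the theorems of Gromov and Bass \cite{Gro,Bas}, $|B_n|$ is comparable to a power of $n$. So there is a $C$ with $|B_{2n}|\le C|B_k|$ for all $n$, where $k=\lfloor n/4\rfloor$. Choose a maximal family of disjoint sets $B_kg_i$ with $g_i\in B_n$. It has at most $C$ members, the sets $V_i=B_{2k}g_i$ cover $B_n=B_n^{-1}$, and $V_iV_i^{-1}\subseteq B_n$. Lemma \ref{lem:small-diameter} now gives (a) for every ball, with $E=X$.

For (b), let $K\subseteq B_r$ and put $a_n=\int\log S_{B_n}1\,d\mu$. This sequence is non-decreasing, and by Jensen's inequality $0\le a_n\le\log|B_n|=o(n)$. Hence $\liminf_n(a_{n+r}-a_n)=0$. Along a subsequence, then, $S_{B_{n+r}}1/S_{B_n}1\to1$ in measure, which gives (b).
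\end{proof}

\subsection{Extensions}

The next proposition is what takes us beyond polynomial growth. The order of the factors in the averaging set matters. We first move $x$ by a very large subset of the normal subgroup, and only then by coset representatives. In this way the large set never has to be compared with its conjugates.

\begin{prop}\label{prop:extension}
Let $N$ be a normal subgroup of $G$. If $N$ is $C_1$-controlled and $G/N$ is $C_2$-controlled, then $G$ is $C_1C_2$-controlled.
\end{prop}

\begin{proof}
Fix an action of $G$, a finite set $K\ni1_G$ and $0<\delta<1/2$. Let $\E_N$ be the conditional expectation on the $N$-invariant sets. Since $N$ is normal, these sets define a factor of $X$ on which $G/N$ acts non-singularly. We denote images in $G/N$ by a bar. Testing against $N$-invariant functions in \eqref{eq:adjoint} shows that $\E_NU_g=U_{\bar g}\E_N$.

Choose a $(\bar K,\delta,C_2+\delta)$-good set $\bar B\subseteq G/N$ for the factor, and regard its associated set $\bar E$ as an $N$-invariant subset of $X$. Lift $\bar B\subseteq\bar K\bar B$ bijectively to sets $B\subseteq B'\subseteq G$. Put
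\[
z=\E_N(S_B1)=S_{\bar B}1,\qquad z'=\E_N(S_{B'\setminus B}1)=S_{\bar K\bar B\setminus\bar B}1 .
\]
Then $z>0$, and $z'\le\delta z$ on $\bar E$. Choose a finite $L\subseteq N$ containing $1_G$, with $K\subseteq BL$ and $KB\subseteq B'L$.

Take finite sets $L_i\supseteq L$ increasing to $N$, and numbers $\eps_i\le\delta$ tending to $0$. Let $W_i\subseteq N$ be $(L_i,\eps_i,C_1+\eps_i)$-good for the action of $N$ on $X$, with associated set $E_i$. We claim that $F=BW$ is good for $G$ when $W=W_i$ and $i$ is large.

Certainly $K\subseteq F$. The products $bw$ are distinct, so $S_F=S_WS_B$. Also
\[
KF\setminus F\subseteq(B'\setminus B)W\ \cup\ B'(LW\setminus W),
\]
and therefore
\[
\frac{S_F1}{S_W1}=A_W(S_B1),\qquad\frac{S_{KF\setminus F}1}{S_W1}\le A_W(S_{B'\setminus B}1)+\frac{S_{LW\setminus W}(S_{B'}1)}{S_W1}.
\]
By Lemma \ref{lem:in-measure} applied to $N$, the two right-hand sides converge in measure to $z$ and to $z'$ as $i\to\infty$. So for large $i$ there is a set $E\subseteq\bar E\cap E_i$ with $\mu(E)>1-2\delta$ on which
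\[
(1+\delta)A_W(S_B1)\ge z\qquad\text{and}\qquad S_{KF\setminus F}1\le2\delta\,S_F1 .
\]

Let $f\ge0$. Since $1_{\bar E}/z$ is $N$-invariant, on $E$ we have
\[
A_Ff=\frac{A_W(S_Bf)}{A_W(S_B1)}\le(1+\delta)\,A_W\Big(\frac{1_{\bar E}}{z}S_Bf\Big).
\]
Using (a) first for $W$ and then for $\bar B$,
\begin{align*}
\int_EA_Ff\,d\mu&\le(1+\delta)(C_1+\delta)\int_{\bar E}\frac{S_Bf}{z}\,d\mu\\
&=(1+\delta)(C_1+\delta)\int_{\bar E}A_{\bar B}(\E_Nf)\,d\mu\\
&\le(1+\delta)(C_1+\delta)(C_2+\delta)\int f\,d\mu .
\end{align*}
As $\delta$ was arbitrary, the proposition follows.
\end{proof}

The remaining ingredient is the following.

\begin{thm}\label{thm:Zd}
For every $d$, the group $\Z^d$ is $2$-controlled.
\end{thm}

We postpone its proof to Section \ref{sec:Zd} and first deduce the main results.

\begin{proof}[Proof of Theorem \ref{thm:nonsingular}]
A finite group is $1$-controlled: take $F=V=G$ in Lemma \ref{lem:small-diameter}. By definition, if every finite subset of a group lies in a $C$-controlled subgroup, then the group is $C$-controlled. So locally finite groups are $1$-controlled. A finitely generated abelian group is an extension of a finite group by some $\Z^d$, so by Theorem \ref{thm:Zd} and Proposition \ref{prop:extension} it is $2$-controlled. Hence so is every countable abelian group. Induction along subnormal series now shows that $G$ is $2^s$-controlled.

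Adjoin to $X$ a fixed point of mass $1/2$, and rescale $\mu$ accordingly. For this action choose $K_n$ and $F_n$ recursively as in Theorem \ref{thm:criterion}, with $C=2^s+1$. Restricting its conclusions to $X$ gives \eqref{eq:limit} and the maximal inequality. The sets $F_n$ increase to $G$, because $K_n\subseteq F_n\subseteq K_{n+1}$. Finally, the fixed point belongs to every $E_n$, and there (b) reads $|K_nF_n\setminus F_n|\le2^{-n}|F_n|$. So $\{F_n\}$ is a F\o lner sequence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
A virtually solvable group has finite abelian length. Choose $\rho>0$ with $\int\rho\,dm=1$ and let $d\mu=\rho\,dm$. Then $U_g(\varphi/\rho)=(\varphi\circ T^g)/\rho$, so
\[
R_F(\varphi,\psi)=\frac{A_F(\varphi/\rho)}{A_F(\psi/\rho)}.
\]
Now apply Theorem \ref{thm:nonsingular} to the numerator and the denominator.
\end{proof}

\subsection{An example}\label{sub:example}

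The following shows that convergence on a dense subspace is not enough, even if we may pass to subsequences. Let $G=\bigoplus_{n\ge1}\Z^n\cong\Z^\infty$ act by translation on $X=\prod_{n\ge1}\Z^n$. Let $\mu=\prod p_n$, where
\[
p_n=(1-2^{-n})\cdot\big(\text{uniform measure on }\{\pm n\}^n\big)+2^{-n}q_n
\]
and $q_n$ is a fully supported probability measure with $q_n(0)=1/2$. The action is non-singular, and it is ergodic by the zero-one law. Consider the F\o lner sequence of cubes $F_n=\prod_{k\le n}[-n,n]^k$.

The value $A_{F_n}f(x)$ is the average of $f$ over $x+F_n$ with weights $p_1\times\dots\times p_n$. So $A_{F_n}f\to\int f\,d\mu$ whenever $f$ is bounded and depends on finitely many coordinates.

On the other hand, a.e.\ $x$ has $x_n\in\{\pm n\}^n$ for all large $n$. The cube $x_n+[-n,n]^n$ then contains $0$ and only one point of $\{\pm n\}^n$. Its $p_n$-mass is at most $2^{1-n}$, while $p_n(0)=2^{-n-1}$. Hence the integrable function $f=\sum_nn1_{\{x_n=0\}}$ satisfies $A_{F_n}f(x)\ge n/4$ for all large $n$.

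\section{The group $\Z^d$}\label{sec:Zd}

We use additive notation in this section. Our sets will be boxes $\{n:|\xi_in|\le\ell_i,\ 1\le i\le d\}$, where the $\xi_i$ are linear functionals. Cutting such a box into orthants and using Lemma \ref{lem:small-diameter} gives (a) with $C=2^d$, and the example above shows that a loss of this kind can really occur.

There are, however, two situations in which a direction costs nothing. One is when the mass of the orbit is spread evenly across the box in that direction. The other is when the box is so long in that direction that extending it would add almost no mass. We will show that if the $\xi_i$ are generic and $\ell_1\ll\ell_2\ll\dots\ll\ell_d$, then every direction except one is of one of these two kinds.

\subsection{Generic skew products}

We recall the Hopf decomposition (see \cite{Aar}), including the short proof since our actions need not be free. Let $G$ act non-singularly on a $\sigma$-finite space and fix an integrable $f_0>0$. The \emph{dissipative part} is the invariant set $\{S_Gf_0<\infty\}$, and the \emph{conservative part} is its complement. We need two facts.
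\begin{enumerate}
\item[(H1)] For every integrable $f\ge0$, $S_Gf<\infty$ a.e.\ on the dissipative part. In particular the decomposition does not depend on $f_0$.
\item[(H2)] If $B$ lies in the conservative part, then a.e.\ $x\in B$ has $T^gx\in B$ for infinitely many $g$.
\end{enumerate}
For (H1), the function $v=f_0/S_Gf_0$ is positive on the dissipative part and satisfies $\sum_gv\circ T^g=1$ there, so $\int v\,S_Gf\le\int f$ by \eqref{eq:adjoint}. For (H2), let $B_k$ be the set of $x\in B$ with at most $k$ returns. Then $\sum_g1_{B_k}\circ T^g\le k$ everywhere, so $\int_{B_k}S_Gf_0\le k\int f_0$, and $B_k$ is null.

Translations of $\R^j$ commute with $T_\xi$ and preserve $\mu\times\mathrm{Leb}$. So the conservative part of $T_\xi$ has the form $Y\times\R^j$, with $Y\subseteq X$ invariant. For the rest of the paper $\rho$ denotes a continuous, strictly positive probability density on $\R^j$.

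The proof of Theorem \ref{thm:dichotomy} is a variant of the Hopf argument. If $n$ is a distant return time, then a very small change in $\xi$ moves $\xi n$ by an amount of order one. An invariant function barely notices the change in $\xi$, and so it cannot notice the resulting translation.

\begin{proof}[Proof of Theorem \ref{thm:dichotomy}]
Let $M$ be the space of $j\times d$ matrices, with the Euclidean norm and Lebesgue measure. We first treat all $\xi$ together, through the action
\[
(x,u,\xi)\mapsto(T^nx,u+\xi n,\xi)
\]
on $X\times\R^j\times M$. Its conservative part has the form $\{(x,u,\xi):(x,\xi)\in\mathcal C\}$. We claim that a bounded invariant function $\Phi$ is independent of $u$ on this set.

By convolving in $u$ with an approximate identity, we may assume that $\Phi$ is Borel, that it is continuous in $u$, and that for a.e.\ $(x,\xi)$,
\begin{equation}\label{eq:invariance}
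\Phi(T^nx,u+\xi n,\xi)=\Phi(x,u,\xi)\qquad\text{for all }n\text{ and }u .
\end{equation}
Fix $R\ge1$. Let $\phi(x,\xi)$ be the restriction of $\Phi(x,\cdot,\xi)$ to $\{|u|\le R\}$, viewed as an element of the separable Banach space of continuous functions on this ball. Let $\Delta_r(x,\xi)$ be the average of $\|\phi(x,\xi+\zeta)-\phi(x,\xi)\|_\infty$ over $|\zeta|\le r$. By the Lebesgue differentiation theorem for vector-valued functions, $\Delta_r\to0$ a.e.\ as $r\to0$. By Egorov's theorem, $\mathcal C$ is, up to a null set, a countable union of sets $B$ on each of which the convergence is uniform.

Fix such a $B$ and apply (H2) to $\{(x,u,\xi):(x,\xi)\in B,\ |u|\le1/2\}$. We find that for a.e.\ $(x,\xi)\in B$ there are infinitely many $n$ with
\[
(T^nx,\xi)\in B\qquad\text{and}\qquad|\xi n|\le1 .
\]
We may also assume that \eqref{eq:invariance} holds at $(x,\xi)$, and at $(x,\xi+\zeta)$ for a.e.\ $\zeta$. Take such an $n\ne0$ and put $r=R/|n|$. For a.e.\ $|\zeta|\le r$,
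\[
\Phi(x,0,\xi)=\Phi(T^nx,\xi n,\xi),\qquad\Phi(x,-\zeta n,\xi+\zeta)=\Phi(T^nx,\xi n,\xi+\zeta).
\]
Since $|\zeta n|\le R$ and $|\xi n|\le R$, it follows that
\[
|\Phi(x,-\zeta n,\xi)-\Phi(x,0,\xi)|\le\|\phi(x,\xi+\zeta)-\phi(x,\xi)\|_\infty+\|\phi(T^nx,\xi+\zeta)-\phi(T^nx,\xi)\|_\infty .
\]
Now average over $|\zeta|\le r$. By rotation invariance, the distribution $\kappa$ of $-\zeta n$ does not depend on $n$, and its support is the whole ball $\{|u|\le R\}$. We obtain
\[
\int|\Phi(x,u,\xi)-\Phi(x,0,\xi)|\,d\kappa(u)\le\Delta_r(x,\xi)+\Delta_r(T^nx,\xi).
\]
The right side tends to $0$ as $|n|\to\infty$, because both points lie in $B$. Hence $\Phi(x,\cdot,\xi)$ is constant on the ball of radius $R$. As $R$ was arbitrary, the claim is proved.

It remains to pass to individual $\xi$. Give $X\times\R^j$ the probability measure $d\tilde\mu=\rho(u)\,d\mu\,du$, and give $M$ a probability measure equivalent to Lebesgue measure. Let $f$ belong to a countable family of bounded functions that is dense in $L^1(\tilde\mu)$. Regard $f$ as a function on $X\times\R^j\times M$, and let $f^*$ be its conditional expectation on the invariant sets.

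By Lemma \ref{lem:coboundaries}, $f-f^*$ is an $L^1$ limit of sums of coboundaries. Passing to a subsequence and using Fubini's theorem, the same is true in the fibre over a.e.\ $\xi$. In that fibre $f^*(\cdot,\cdot,\xi)$ is invariant, so it is the conditional expectation of $f$ on the $T_\xi$-invariant sets. The conservative part of $T_\xi$ is the fibre of the conservative part considered above, since both are defined by $\sum_n\omega_n(x)\rho(u+\xi n)=\infty$. Thus, for a.e.\ $\xi$, a dense set of integrable $T_\xi$-invariant functions are independent of $u$ on the conservative part. Hence all invariant functions are.

If $T$ is ergodic, then the conservative part $Y\times\R^j$ is null or conull. In the second case every invariant function is a $T$-invariant function of $x$, and so it is constant.
\end{proof}

\subsection{Equidistribution in slabs}

We begin with a one-dimensional ergodic theorem, in which the averaging sets are allowed to be infinite.

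\begin{lem}\label{lem:slab}
Let $\Z^d$ act on a probability space, let $\eta:\Z^d\to\R$ be a homomorphism, and let $W_L=\{n:|\eta n|\le L\}$. Suppose that $S_{W_L}1<\infty$ a.e.\ for every $L$. Then there are integers $L_i\to\infty$ such that, for every $R\ge0$ and $f\in L^1$,
\[
\frac{S_{W_{L_i+R}}1}{S_{W_{L_i}}1}\to1\qquad\text{and}\qquad A_{W_{L_i}}f\to\E(f|\I)\qquad\text{in measure.}
\]
\end{lem}

\begin{proof}
The set $W_L$ is the union of $\eta^{-1}[0,L]$ and $\eta^{-1}[-L,0]$, and the difference set of each lies in $W_L$. By Lemma \ref{lem:small-diameter}, $A_{W_L}$ has norm at most $2$ on $L^1$.

For integer $L$, the set $W_L$ is also a union of $2L$ sets whose difference sets lie in $W_1$. The same lemma gives $\int S_{W_L}1/S_{W_1}1\le2L$. By Jensen's inequality, the non-decreasing sequence
\[
a_L=\int\log\frac{S_{W_L}1}{S_{W_1}1}
\]
satisfies $0\le a_L\le\log2L$. So we can choose $L_i\ge i$ with $a_{L_i+i}-a_{L_i}<1/i$, which gives the first limit. Since $n+W_L\subseteq W_{L+|\eta n|}$, the second limit follows from Lemma \ref{lem:in-measure}.
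\end{proof}

Now fix an action of $\Z^d$ on $(X,\mu)$. Choose an invertible $d\times d$ matrix with rows $\xi_1,\dots,\xi_d$ such that, for every $j$, the matrix $\xi^{(j)}$ of its first $j$ rows satisfies the conclusion of Theorem \ref{thm:dichotomy}. Almost every matrix will do.

Let $Y_j\times\R^j$ be the conservative part of $T_{\xi^{(j)}}$. The set $Y_d$ is null by (H2), because only finitely many $n$ have $\xi^{(d)}n$ in a given bounded set. For $1\le k\le d$ let $X_k$ be the set of $x$ for which $k$ is the least index $j\ge1$ with $x\notin Y_j$. The $X_k$ are invariant and partition $X$ up to a null set.

For $x\in X_k$ define a measure on $\R^{k-1}$ by
\[
\lambda_{x,L}=\sum_{n:\,|\xi_kn|\le L}\omega_n(x)\,\delta_{\xi^{(k-1)}n}.
\]
When $k=1$ we understand $\R^0$ to be a point of Lebesgue measure one.

\begin{prop}\label{prop:equidistribution}
For each $k$ there is a sequence $L_i\to\infty$ with the following property. For a.e.\ $x\in X_k$ the measures $\lambda_{x,L}$ are locally finite, and there are numbers $c_i(x)>0$ such that
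\[
\frac{\lambda_{x,L_i+R}}{c_i(x)}\to\mathrm{Leb}\qquad\text{vaguely, for every integer }R\ge0 .
\]
\end{prop}

\begin{proof}
Assume $\mu(X_k)>0$, and put $j=k-1$ and $\eta=\xi_k$. Consider $T_{\xi^{(j)}}$ on $X_k\times\R^j$, with the probability measure proportional to $\rho(u)\,d\mu\,du$. Write $\tilde S$ for the sums associated with this action. For a function $v\ge0$ on $\R^j$,
\begin{equation}\label{eq:slab-sum}
\rho(u)\,\tilde S_{W_L}(v/\rho)(x,u)=\int v(u+t)\,d\lambda_{x,L}(t).
\end{equation}

The action $T_{\xi^{(k)}}$ is dissipative on $X_k\times\R^j\times\R$. Apply (H1) to the function $\rho(u)1_{\{|u'|\le L+1\}}$, where $u'$ is the last coordinate, and evaluate at points with $|u'|\le1$. This shows that \eqref{eq:slab-sum} is finite a.e.\ when $v=\rho$. So $\lambda_{x,L}$ is locally finite for a.e.\ $x$, and Lemma \ref{lem:slab} applies. Let $L_i$ be the sequence it provides.

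If $j\ge1$ then $X_k\subseteq Y_j$, so by Theorem \ref{thm:dichotomy} the invariant functions on $X_k\times\R^j$ depend only on $x$. For $j=0$ this is trivial. Hence, for $v\in C_c(\R^j)$, the conditional expectation of $v/\rho$ on the invariant sets is the constant $\int v\,du$.

Fix a countable family of functions $v\in C_c(\R^j)$ that determines vague convergence, and put $c_i=\int\rho(u+t)\,d\lambda_{x,L_i}(t)$. After passing to a subsequence, the limits in Lemma \ref{lem:slab} hold almost everywhere. That is, for a.e.\ $(x,u)$, all $v$ in the family and all integers $R\ge0$,
\[
\frac1{c_i}\int v(u+t)\,d\lambda_{x,L_i}(t)\to\int v,\qquad\frac1{c_i}\int\rho(u+t)\,d(\lambda_{x,L_i+R}-\lambda_{x,L_i})(t)\to0 .
\]
For a.e.\ $x$ we may fix one such $u$. Since Lebesgue measure is translation invariant, the first limit says that $\lambda_{x,L_i}/c_i\to\mathrm{Leb}$ vaguely. Since $\rho$ is continuous and positive, the second says that $(\lambda_{x,L_i+R}-\lambda_{x,L_i})/c_i\to0$ vaguely.
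\end{proof}

We will use the proposition in the following form. Let $D\subseteq D^+$ be closed boxes of positive volume in $\R^{k-1}$. Then for a.e.\ $x\in X_k$,
\begin{equation}\label{eq:boxes}
\frac{\lambda_{x,L_i+R}(D^+)}{\lambda_{x,L_i}(D)}\to\frac{\mathrm{Leb}(D^+)}{\mathrm{Leb}(D)},\qquad\sup_{u\in D}\frac{\lambda_{x,L_i}(D-u)}{\lambda_{x,L_i}(D)}\to1 .
\end{equation}
For the uniformity in the second limit, note that each $D-u$ is contained in one of finitely many translates of a box slightly larger than $D$.

\subsection{The averaging sets}

\begin{proof}[Proof of Theorem \ref{thm:Zd}]
Keep the action and the notation of the previous section. Let $K\subseteq\Z^d$ be finite, with $0\in K$, and let $\delta>0$. Choose an integer $R\ge1$ with $|\xi_in|\le R$ for all $n\in K$ and all $i$. Choose $\ell_0\ge R$ with $(1+R/\ell_0)^d<1+\delta$. For numbers $\ell_1,\dots,\ell_d\ge\ell_0$, to be determined, put
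\[
\Sigma_k=\{n:|\xi_in|\le\ell_i\text{ for }i\le k\},\qquad\Sigma_k^+=\{n:|\xi_in|\le\ell_i+R\text{ for }i\le k\}.
\]
Our set is $F=\Sigma_d$. It is finite and contains $K$. For every $k$ we have $F\subseteq\Sigma_k$ and $K+F\subseteq\Sigma_k^+$.

We choose the $\ell_k$ in order. Suppose that $\ell_1,\dots,\ell_{k-1}$ have been chosen, and let
\[
D_k=\prod_{i<k}[-\ell_i,\ell_i],\qquad D_k^+=\prod_{i<k}[-\ell_i-R,\ell_i+R].
\]
For $x\in X_k$ we have $S_{\Sigma_k}1(x)=\lambda_{x,\ell_k}(D_k)$ and $S_{\Sigma_k^+}1(x)=\lambda_{x,\ell_k+R}(D_k^+)$. Also $\mathrm{Leb}(D_k^+)<(1+\delta)\mathrm{Leb}(D_k)$. Take $\ell_k$ from the sequence in Proposition \ref{prop:equidistribution}, above all lower bounds imposed at earlier steps. By \eqref{eq:boxes}, if $\ell_k$ is large enough then for all $x\in X_k$ outside a set of measure less than $\delta/2d$,
\begin{align}
S_{\Sigma_k^+}1(x)&\le(1+\delta)S_{\Sigma_k}1(x),\label{eq:one}\\
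\lambda_{x,\ell_k}(D_k-\xi^{(k-1)}n)&\le(1+\delta)S_{\Sigma_k}1(x)\qquad\text{for all }n\in\Sigma_k.\label{eq:two}
\end{align}
The series $S_{\Sigma_k}1$ converges a.e.\ on $X_k$. Hence, outside a further set of measure less than $\delta/2d$, a fixed finite subset of $\Sigma_k$ carries at least $1/(1+\delta)$ of its sum. We require $\ell_{k+1},\dots,\ell_d$ to be so large that $F$ contains this subset. Then also
\begin{equation}\label{eq:three}
S_{\Sigma_k}1(x)\le(1+\delta)S_F1(x).
\end{equation}

Let $E_k$ be the set of $x\in X_k$ at which \eqref{eq:one}, \eqref{eq:two} and \eqref{eq:three} hold, and let $E=\bigcup_kE_k$. Then $\mu(E)>1-\delta$. On $E_k$, by \eqref{eq:one} and \eqref{eq:three},
\[
S_{(K+F)\setminus F}1\le S_{\Sigma_k^+}1-S_F1\le\big((1+\delta)^2-1\big)S_F1 .
\]
This is condition (b) of Definition \ref{def:good}.

We turn to condition (a). Let $f\ge0$. By \eqref{eq:three}, \eqref{eq:adjoint} and the symmetry of $\Sigma_k$,
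\[
\int_{E_k}A_Ff\,d\mu\le(1+\delta)\int_{E_k}\frac{S_{\Sigma_k}f}{S_{\Sigma_k}1}\,d\mu=(1+\delta)\int_{X_k}fh\,d\mu,
\]
where
\[
h(y)=\sum_{n\in\Sigma_k}\frac{1_{E_k}(T^ny)}{S_{\Sigma_k}1(T^ny)}.
\]
To bound $h$ we cut $\Sigma_k$ in the $k$-th direction only. Write $\Sigma_k=V\cup(-V)$, with $V=\{n\in\Sigma_k:\xi_kn\ge0\}$. Suppose that $n\in V$ and $x=T^ny\in E_k$. Every $p\in V$ satisfies
\[
|\xi_k(p-n)|\le\ell_k,\qquad\xi^{(k-1)}(p-n)\in D_k-\xi^{(k-1)}n,\qquad\omega_p(y)=\omega_n(y)\,\omega_{p-n}(x).
\]
Summing over $p$ and using \eqref{eq:two},
\[
S_V1(y)\le\omega_n(y)\,\lambda_{x,\ell_k}(D_k-\xi^{(k-1)}n)\le(1+\delta)\,\omega_n(y)\,S_{\Sigma_k}1(x).
\]
So the term of $h(y)$ indexed by $n$ is at most $(1+\delta)\omega_n(y)/S_V1(y)$, and the terms with $n\in V$ add up to at most $1+\delta$. The same argument applies to $-V$. Thus $h\le2(1+\delta)$, and summing over $k$ gives
\[
\int_EA_Ff\,d\mu\le2(1+\delta)^2\int f\,d\mu .
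\]
Given $\eps>0$, the set $F$ is therefore $(K,\eps,2+\eps)$-good once $\delta$ is small enough.
\end{proof}

\end{document}
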